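\documentclass[a4paper]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{conv}[thm]{Convention}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Hyp}{\mathbb H}
\newcommand{\Disc}{\mathbb D}
\newcommand{\Teich}{\mathcal T}
\newcommand{\M}{\mathcal M}
\newcommand{\g}{\mathfrak g}
\DeclareMathOperator{\PMod}{PMod}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\area}{area}

\title{Lyapunov exponents of isomonodromic dynamics in genus zero}
\author{Claude}
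\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A holomorphic family of punctured spheres acts by monodromy on the compact components of $\PSL(2,\R)$ character varieties found by Deroin and Tholozan. We compute the mean sum of the Lyapunov exponents of this nonlinear action along the geodesic flow, for every family over a hyperbolic curve of finite area. It is proportional to the Weil--Petersson area of the family. For four punctures, this gives the exact Lyapunov exponent of the Painlev\'e VI monodromy on its compact real component. We deduce that the components provide a continuum of pairwise non-isomorphic measure-preserving actions of the pure mapping class group.
\end{abstract}

\maketitle

\section{Introduction}

When a Riemann surface moves in a family, its cohomology is transported by a linear symplectic cocycle. Kontsevich and Forni showed that the sum of the nonnegative Lyapunov exponents of this cocycle is a characteristic number \cite{Kon97,For02}. It can often be evaluated exactly \cite{EKZ14}. Replacing cohomology by a compact character variety gives a nonlinear system, which Forni--Goldman introduced over the Teichm\"uller flow \cite{FG18}. For punctured spheres and rank two, the transport is the monodromy of the Garnier systems. The first of these is the sixth Painlev\'e equation.

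The problem we address is to compute the Lyapunov exponents of such a nonlinear system with respect to its symplectic measure. As far as we know, exact values have appeared in the literature only when the action is a finite quotient of a linear one. We solve the problem for the Deroin--Tholozan components of the four-punctured sphere. For any number of punctures, we obtain the mean of the sum of the exponents.

\subsection{The results}

Let $\Sigma$ be a sphere with $n\geq4$ labelled punctures and put $m=n-3$. Choose $\theta=(\theta_1,\ldots,\theta_n)$ with
\[
\theta_i>0,\qquad \lambda:=1-\theta_1-\ldots-\theta_n>0.
\]
The \emph{Deroin--Tholozan component} $X=X_\theta$ is a compact symplectic manifold of dimension $2m$. Its points are classes of representations $\pi_1(\Sigma)\to\PSL(2,\R)$ whose peripheral holonomies are rotations by the angles $2\pi\theta_i$, see Section~\ref{sec:prelim}. The pure mapping class group $\PMod(\Sigma)$ acts on $X$ and preserves the symplectic probability measure $\mu$.

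Let $B=\Gamma\backslash\Hyp$ be a hyperbolic Riemann surface of finite area, with curvature $-1$ and Euler characteristic $e(B)$. By a \emph{family} we mean a holomorphic map from $B$ to the moduli space $\M_{0,n}$. Its monodromy $\Gamma\to\PMod(\Sigma)$ makes $\Gamma$ act on $X$, and the geodesic flow of $B$ lifts to $\Gamma\backslash(T^1\Hyp\times X)$. The derivative along $X$ has Lyapunov exponents $\pm\chi_1,\ldots,\pm\chi_m$, where $\chi_1\geq\ldots\geq\chi_m\geq0$. They are $\Gamma$-invariant measurable functions on $X$, see Section~\ref{sec:exponents}.

The monodromy around a cusp of $B$ is a product $\prod_\gamma T_\gamma^{k_\gamma}$ of Dehn twists along disjoint non-peripheral curves, with $k_\gamma>0$. The product may be empty. If $\gamma$ separates $j$ punctures from the other $n-j$, we set
\[
w(\gamma):=(j-1)(n-j-1).
\]

\begin{thmx}\label{thm:A}
For every family and every $\theta$,
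\begin{equation}\label{eq:main}
\int_X(\chi_1+\ldots+\chi_m)\,d\mu
=\frac{\lambda}{(n-1)(n-2)\,|e(B)|}\sum_{\text{cusps}}\ \sum_\gamma k_\gamma\,w(\gamma).
\end{equation}
If the family is not constant, then $\chi_1>0$ almost everywhere.
\end{thmx}

The formula depends on the $n$ angles only through $\lambda$. On the Deligne--Mumford compactification of $\M_{0,n}$, the class $\kappa_1$ is the sum of the boundary divisors with coefficients $w(\gamma)/(n-1)$ \cite{AC98}. The Weil--Petersson form, normalized so that $\M_{0,4}$ has area $2\pi^2$, has class $2\pi^2\kappa_1$ \cite{Wol83}. The right-hand side of \eqref{eq:main} is therefore
\[
\frac{\lambda}{\pi(n-2)}\cdot\frac{\area_{\mathrm{WP}}(B)}{\area_{\mathrm{hyp}}(B)}.
\]

The simplest family moves one puncture and fixes the others. It has $|e(B)|=n-3$ and $n-1$ cusps, each with a single twist of weight $n-3$. Hence, for this family,
\begin{equation}\label{eq:moving}
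\int_X(\chi_1+\ldots+\chi_m)\,d\mu=\frac{\lambda}{n-2}.
\end{equation}
When $n=4$, its base is $\M_{0,4}$ and $\Gamma=\PMod(\Sigma)$ is the level two congruence subgroup of $\PSL(2,\mathbb Z)$. We can then compare the derivative of a mapping class on the sphere $X$ with its norm as a matrix.

\begin{thmx}\label{thm:B}
Let $n=4$ and $B=\M_{0,4}$. Then $\chi_1=\lambda/2$ almost everywhere. Consequently, for almost every $(\zeta,x)\in\partial\Hyp\times X$,
\[
\lim_{k\to\infty}\frac{\log\|D_x\varphi_k\|}{\log\|\varphi_k\|}=\lambda
\]
for every sequence $\varphi_k\in\Gamma$ such that $\varphi_k^{-1}\cdot i$ converges to $\zeta$ within bounded distance of a geodesic ray.
\end{thmx}

By the Okamoto symmetries, Theorem~\ref{thm:B} covers every real parameter of Painlev\'e VI outside the reflection walls, see Remark~\ref{rem:okamoto}.

After rescaling, all the manifolds $X_\theta$ are symplectomorphic to $\CP^m$. Theorem~\ref{thm:A} distinguishes the actions on them, even as measure-preserving actions.

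\begin{thmx}\label{thm:C}
If there is a measure-preserving $\PMod(\Sigma)$-equivariant map $X_\theta\to X_{\theta'}$, then $\lambda'\leq\lambda$. In particular, $\lambda$ is an invariant of measurable conjugacy.
\end{thmx}

We do not determine the individual exponents when $n\geq5$. We also make no claim about the entropy of a single mapping class.

Earlier results on these actions are qualitative. Maret proved that $\PMod(\Sigma)$ acts ergodically on $X$ \cite{Mar22}, and Bouilly--Faraco--Maret proved that infinite orbits are dense \cite{BFM25}. Invariant measures are studied in \cite{BM26}. Cantat--Dupont--Martin-Baillon classified stationary measures on Markov surfaces \cite{CDM24}. On the complex Painlev\'e surfaces, the topological entropy of a mapping class is known \cite{IU07,CL09}. It is independent of the parameters, unlike the exponent in Theorem~\ref{thm:B}.

The proof of Theorem~\ref{thm:A} first expresses the sum of the exponents as a curvature integral, by the argument of Kontsevich and Forni. The main difficulty is to evaluate this integral, because the relevant complex structures on $X$ degenerate at the cusps. We avoid describing the degeneration. At each cusp, the monodromy preserves a toric structure on $X$ \cite{DT19}, whose action variables are areas of hyperbolic triangles \cite{Mar24}. The generators of the torus define an anticanonical section for every compatible complex structure at once, and the Schwarz lemma controls that section. What remains is an integral over a simplex.

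That last integral is the functional used by Donaldson for toric K-stability \cite{Don02}. Averaged Maslov invariants of Hamiltonian diffeomorphisms, of which our curvature integral is a relative, were studied by Py \cite{Py06} and Shelukhin \cite{She14}.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} recalls the results we need on $X$ and describes the Dehn twists in terms of triangles. In Section~\ref{sec:complex} we construct compatible complex structures on $X$ that vary holomorphically over Teichm\"uller space. Section~\ref{sec:exponents} relates their curvature to the exponents. The three theorems are proved in Section~\ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

Write $\pi_1(\Sigma)=\langle c_1,\ldots,c_n: c_1\cdots c_n=1\rangle$. We regard $G=\PSL(2,\R)$ as the group of holomorphic automorphisms of the unit disc $\Disc$. A counterclockwise rotation by $2\pi t$, with $t\in(0,1)$, has a \emph{preferred lift} to the universal cover of $G$, namely the lift with translation number $t$. Let $\mathbf z$ be the central element with translation number $1$.

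The space $X$ consists of the conjugacy classes of representations $\rho$ such that each $\rho(c_i)$ is a rotation by $2\pi\theta_i$ and the product of their preferred lifts is $\mathbf z$. The conventions of \cite{DT19,Mar24} are recovered by reversing the orientation of the hyperbolic plane and setting $\alpha_i=2\pi(1-\theta_i)$. Let $\Teich$ be the Teichm\"uller space of $\Sigma$.

\begin{thm}[\cite{DT19}, see also \cite{Mar22}]\label{thm:DT}
The following hold.
\begin{enumerate}
\item The space $X$ is a compact connected real-analytic manifold of dimension $2m$. Its representations send every essential simple closed curve to a nontrivial rotation.
\item For every $\tau\in\Teich$ and $[\rho]\in X$, there is a unique $\rho$-equivariant holomorphic map $f\colon\widetilde\Sigma\to\Disc$. It is not constant. The pulled-back metric has cone angle $2\pi(\theta_i+k_i)$ at the $i$th puncture, for an integer $k_i\geq0$. The number of zeros of $df$ on $\Sigma$, counted with multiplicity, is $m-\sum k_i$.
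\end{enumerate}
\end{thm}

The tangent space $T_{[\rho]}X$ is the image of $H^1_c(\Sigma,\g_\rho)$ in $H^1(\Sigma,\g_\rho)$, where $\g_\rho$ is the adjoint local system. The Goldman symplectic form is a nonzero constant multiple of
\begin{equation}\label{eq:goldman}
([\eta],[\eta'])\longmapsto\int_\Sigma\tr(\eta\wedge\eta'),
\end{equation}
where $\eta$ and $\eta'$ are closed and compactly supported \cite{GHJW97}.

\subsection{Triangles and twists}

Fix a pants decomposition of $\Sigma$. It has $m$ curves and $m+1$ pairs of pants. We use the triangles of \cite[\S3]{Mar24}. That paper treats one decomposition in detail, so we recall why the construction applies to all of them.

The boundary holonomies of a pair of pants $P$ are rotations by angles $2\pi t_1,2\pi t_2,2\pi t_3$ whose product is trivial. By \cite[\S3.1]{Mar24}, the product of their preferred lifts is $\mathbf z^{e_P}$ with $e_P\in\{1,2\}$. A triple with $e_P=1$ exists exactly when $t_1+t_2+t_3\leq1$, and it is unique up to conjugation. Its fixed points span a triangle with angles $\pi t_k$, which is a point in the case of equality.

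The parameters on the two sides of a pants curve add up to $1$. Multiplying the relations gives $\sum_Pe_P-m=1$, so $e_P=1$ for every $P$. Let
\[
u_P:=(1-t_1-t_2-t_3)/\lambda\geq0
\]
be the area of the triangle of $P$ divided by $\pi\lambda$. Then $\sum_Pu_P=1$.

Choose a side $S$ of a pants curve $\gamma$, and orient $\gamma$ so that it is a product of conjugates of the $c_i$ in $S$. Let $\theta_\gamma$ be the sum of the $\theta_i$ over the punctures of $S$, and let $u_\gamma:=\sum_{P\subset S}u_P$. Summing over the pants of $S$ shows that
\begin{equation}\label{eq:angle}
\rho(\gamma)\text{ is a rotation by }2\pi(\theta_\gamma+\lambda u_\gamma).
\end{equation}
By Goldman's theorem \cite{Gol86}, the Hamiltonian flow of this angle conjugates $\rho|_{\pi_1(S)}$ by the rotations that commute with $\rho(\gamma)$. Its speed is a constant independent of $\gamma$, and the flows of disjoint curves commute.

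\begin{conv}
We let $\omega$ be a multiple of the Goldman form for which the flow of $u_\gamma$ makes one full turn in time $1$. This determines $\omega$ up to sign. The sign is fixed in Proposition~\ref{prop:J}.
\end{conv}

\begin{lem}\label{lem:toric}
For every pants decomposition, there is a symplectomorphism from $X$ to $\CP^m$, with lines of area $1$, under which $u_P=|z_P|^2/|z|^2$. The twist $T_\gamma$ is the time-one map of the Hamiltonian $\pm H_\gamma$, where
\[
H_\gamma:=\theta_\gamma u_\gamma+\tfrac12\lambda u_\gamma^2
\]
and the sign is independent of $\gamma$.
\end{lem}

\begin{proof}
The functions $u_\gamma$ generate an action of an $m$-torus. The dual graph of the decomposition is a tree, so the $u_\gamma$ and the $u_P$ span the same lattice of functions modulo constants. Every point of the simplex $\{u_P\geq0,\ \sum u_P=1\}$ is attained: define the angles by \eqref{eq:angle} and glue the corresponding representations of the pants.

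If all the $u_P$ are positive, then the image of each pair of pants has trivial centralizer. Working outwards from one pair of pants, we see that the torus acts freely at such a point. The action is thus effective, and the first claim follows from Delzant's theorem \cite{Del88}.

The twist $T_\gamma^{\pm1}$ conjugates $\rho|_{\pi_1(S)}$ by $\rho(\gamma)$. By \eqref{eq:angle}, it follows the flow of $u_\gamma$ for the time $\theta_\gamma+\lambda u_\gamma$. This is the second claim.
\end{proof}

In particular, $\mu=\omega^m$. Since Dehn twists generate $\PMod(\Sigma)$, this group acts by Hamiltonian diffeomorphisms.

\subsection{A vanishing theorem}

We need one result from symplectic topology.

\begin{thm}[\cite{EP03,Bra11}]\label{thm:vanishing}
Let $Y$ be a bundle over a closed oriented surface with fibre $(\CP^m,\omega)$ and Hamiltonian transition maps. Let $V$ be its vertical tangent bundle. Let $\overline\Omega$ be a closed $2$-form that restricts to $\omega$ on the fibres and satisfies $\int_Y\overline\Omega^{m+1}=0$. Then
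\[
\int_Yc_1(V)\wedge\overline\Omega^m=0.
\]
\end{thm}

Over the sphere, this integral is a nonzero multiple of Polterovich's action--Maslov invariant of the clutching loop \cite{Pol97}. The cited result is that this invariant vanishes for $\CP^m$. The general case follows because the structure group is connected, so that $Y$ is pulled back from the sphere by a map of degree one.

\section{A holomorphic family of complex structures}\label{sec:complex}

This section proves the following statement.

\begin{prop}\label{prop:J}
For one choice of the sign of $\omega$, there are $\omega$-compatible complex structures $J(\tau,x)$ on $T_xX$ with the following properties.
\begin{enumerate}
\item They are real-analytic in $(\tau,x)\in\Teich\times X$ and equivariant under $\PMod(\Sigma)$.
\item The $(-i)$-eigenspace $F(\tau,x)\subset T_xX\otimes\C$ depends holomorphically on $\tau$.
\end{enumerate}
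\end{prop}

We will pull back the complex structure of $\CP^m$ by the branch divisor of $f$. This map already appears in \cite{DT19,Mon16}. The compatibility with $\omega$ is a form of the Hodge--Riemann relations with coefficients, as in \cite{Zuc79}. We give a direct proof, valid for all real $\theta$.

\subsection{The branch divisor}

Near a point of $X$, choose representatives $\rho_x$ that depend real-analytically on $x$. Choose in the same way elements $g_i(x)\in G$ such that $g_i^{-1}\rho_x(c_i)g_i$ is the map $w\mapsto e^{2\pi i\theta_i}w$. Both choices extend holomorphically to complex values of $x$, with values in $\PSL(2,\C)$.

A point $\tau$ identifies $\Sigma$ with $\CP^1\smallsetminus\{p_1,\ldots,p_n\}$, where the $p_i$ are holomorphic in $\tau$. Consider the flat $\CP^1$-bundle with holonomy $\rho_x$. If $z$ is a coordinate centred at $p_i$, then $z^{-\theta_i}g_i^{-1}(w)$ is a single-valued fibre coordinate. We use it to extend the bundle over $p_i$. This gives a holomorphic family of ruled surfaces, parametrized by $(\tau,x)$.

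For real $x$, the map $f$ of Theorem~\ref{thm:DT} satisfies $g_i^{-1}f=z^{\theta_i}h(z)$ near $p_i$. The function $h$ extends holomorphically to $0$, because $|h|\leq|z|^{-\theta_i}$ and $\theta_i<1$. So $f$ is a section of the ruled surface. Its normal bundle $N$ is $f^*T\Disc$, extended by the frames $z^{\theta_i}\partial_w$. We have
\[
d(z^{\theta_i}h)=z^{\theta_i}(\theta_ih+zh')\,dz/z.
\]
Hence $df$ is a holomorphic section of $K_{\CP^1}(p_1+\ldots+p_n)\otimes N$. By Theorem~\ref{thm:DT}, its divisor has degree $n-3$. Therefore
\begin{equation}\label{eq:N}
\deg N=-1,\qquad H^0(N)=H^1(N)=0.
\end{equation}

By Kodaira's stability theorem \cite{Kod63}, the section deforms uniquely and holomorphically with $(\tau,x)$, also in the complex directions. For real $x$, the deformed section is again the one given by Theorem~\ref{thm:DT}, since a ruled surface has at most one section of negative self-intersection. The divisor of $df$ thus defines a holomorphic map
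\[
(\tau,x)\longmapsto \mathcal D(\tau,x)\in\operatorname{Sym}^m\CP^1=\CP^m.
\]
For real $x$, we define $F(\tau,x):=\ker d_x\mathcal D\subset T_xX\otimes\C$. It has dimension at least $m$.

\subsection{Positivity}

Fix $\tau$ and $x=[\rho]\in X$. We view $\g_\C$ as the space of vector fields $(A_0+A_1w+A_2w^2)\partial_w$. Conjugation with respect to $\g$ sends this field to $-(\bar A_2+\bar A_1w+\bar A_0w^2)\partial_w$.

At a point $z\in\widetilde\Sigma$, let $\mathfrak b$ be the space of fields that vanish at $f(z)$, and let $\mathfrak n\subset\mathfrak b$ consist of those that vanish to second order. Both form holomorphic subbundles. Let $\mathfrak k$ be the complexified Lie algebra of the stabilizer of $f(z)$ in $G$. Then
\[
\g_\C=\mathfrak n\oplus\mathfrak k\oplus\bar{\mathfrak n},\qquad
\mathfrak b=\mathfrak n\oplus\mathfrak k,\qquad \tr(\mathfrak b\,\mathfrak n)=0.
\]
The Hermitian form $\tr(A\bar A)$ is negative on $\mathfrak k$ and positive on $\mathfrak n$.

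Call a closed $\g_\rho\otimes\C$-valued $1$-form \emph{tame} if, near each $p_i$, it is $O(|z|^{\theta_i-1})$ and is the differential of a section that is $O(|z|^{\theta_i})$. Cutting off these sections gives compactly supported forms in the same class that converge to the given form in $L^2$. Hence \eqref{eq:goldman} remains valid for tame forms.

\begin{lem}\label{lem:representative}
Every $\xi\in F(\tau,x)$ is represented by a tame form whose $(1,0)$-part takes values in $\mathfrak k$ and whose $(0,1)$-part takes values in $\mathfrak n$.
\end{lem}

\begin{proof}
Take a holomorphic curve $\rho_\varepsilon$ tangent to $\xi$, with sections $f_\varepsilon$. A dot denotes the derivative at $\varepsilon=0$. The class $\xi$ is given by the cocycle $c(\delta)=\dot\rho(\delta)\rho(\delta)^{-1}$.

\emph{Step 1.} Locally, $df_\varepsilon$ is a unit times a Weierstrass polynomial. The coefficients of this polynomial have zero derivative, because $d\mathcal D(\xi)=0$. It follows that $a:=\dot f'/f'$ is holomorphic on $\widetilde\Sigma$. Put
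\[
\sigma_0(z):=\big(\dot f(z)+a(z)(w-f(z))\big)\partial_w.
\]
Where $f'\neq0$, the class of $\sigma_0$ modulo $\mathfrak n$ is the $1$-jet at $f(z)$ of the vector field $\partial_\varepsilon(f_\varepsilon\circ f^{-1})$. So $\sigma_0$ satisfies, modulo $\mathfrak n$, the relation
\begin{equation}\label{eq:affine}
\sigma(\delta z)=\Ad\rho(\delta)\,\sigma(z)+c(\delta),\qquad\delta\in\pi_1(\Sigma).
\end{equation}

Near $p_i$, choose the coordinate $w$ so that $g_i=1$ at $\varepsilon=0$, and write $g_i^{-1}f_\varepsilon=z^{\theta_i}h_\varepsilon$. Set $q_\varepsilon=\theta_ih_\varepsilon+zh_\varepsilon'$. As above, $a_i:=\dot q/q$ is holomorphic, including at $z=0$. The function
\[
\sigma_i:=\dot g_i+\big(z^{\theta_i}\dot h+a_i(w-f)\big)\partial_w
\]
agrees with $\sigma_0$ modulo $\mathfrak n$, and it satisfies \eqref{eq:affine} exactly for $\delta=c_i$. With a partition of unity, we obtain a smooth solution $\sigma$ of \eqref{eq:affine} that is congruent to $\sigma_0$ modulo $\mathfrak n$ and equals $\sigma_i$ near $p_i$.

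The form $\eta:=d\sigma$ represents $\xi$. Let $\ev\colon\g_\C\to N$ be evaluation at $f(z)$. Differentiating $\ev(\sigma)=\dot f$ gives $\ev(\eta)+a\,df=d\dot f$, so $\ev(\eta)=0$. Thus $\eta$ takes values in $\mathfrak b$. Its part $\eta^{0,1}=\bar\partial(\sigma-\sigma_0)$ takes values in $\mathfrak n$. Near $p_i$, we have
\begin{equation}\label{eq:eta}
\eta=da_i\cdot(w-f)\partial_w.
\end{equation}
The section $\sigma_i-\dot g_i-a_i(0)w\partial_w$ is a primitive of size $O(|z|^{\theta_i})$, so $\eta$ is tame.

\emph{Step 2.} If $s$ is a section of $\mathfrak n$, then $\eta+ds$ still takes values in $\mathfrak b$, and its $(0,1)$-part still takes values in $\mathfrak n$. Its $(1,0)$-part lies in $\mathfrak k$ exactly when the conjugate of that part is killed by $\ev$. The map $\ev$ identifies $\bar{\mathfrak n}$ with $N$. Since $f$ is holomorphic, the condition on $\nu:=\ev(\bar s)$ is
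\[
\bar\partial\nu=-\ev\big(\overline{\eta^{1,0}}\big).
\]
By \eqref{eq:eta}, the right-hand side near $p_i$ is $h\,(1-|f|^2)\,\overline{da_i}$ in the frame $z^{\theta_i}\partial_w$. It is therefore H\"older continuous on $\CP^1$. By \eqref{eq:N}, there is a solution $\nu$ of class $C^1$, and it is smooth on $\Sigma$. The corresponding section is given by
\[
\bar s=\nu\cdot\frac{(1-\bar fw)^2}{(1-|f|^2)^2}\,\partial_w,
\]
where $\nu$ is written in the frame $\partial_w$. Near $p_i$, this gives $s=O(|z|^{\theta_i})$ and $ds=O(|z|^{\theta_i-1})$. So $\eta+ds$ is the required form.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:J}]
Represent $\xi,\xi'\in F$ by forms $\eta,\eta'$ as in Lemma~\ref{lem:representative}. Since $\tr(\mathfrak k\,\mathfrak n)=0$, we have $\tr(\eta\wedge\eta')=0$. Thus $F$ is isotropic and has dimension exactly $m$.

Write locally $\eta=A\,dz+A'd\bar z$ with $A\in\mathfrak k$ and $A'\in\mathfrak n$. Then
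\[
i\tr(\eta\wedge\bar\eta)=\big(\tr(A\bar A)-\tr(A'\bar A')\big)\,i\,dz\wedge d\bar z
\]
is negative wherever $\eta\neq0$. The form $i\omega(\xi,\bar\xi)$ is therefore definite on $F$, with a sign independent of $(\tau,x)$. It follows that $F$ is the $(-i)$-eigenspace of a complex structure compatible with $\omega$, for one choice of sign of $\omega$.

The holomorphic map $d_x\mathcal D$ has maximal rank, so its kernel varies holomorphically. This gives the stated regularity. Equivariance follows from the uniqueness of $f$.
\end{proof}

\section{Exponents and curvature}\label{sec:exponents}

Fix a family over $B=\Gamma\backslash\Hyp$ and lift it to a holomorphic map $\tau\colon\Hyp\to\Teich$. Let $W:=\Gamma\backslash(\Hyp\times X)$ and let $V$ be its vertical tangent bundle. The images of the sets $\Hyp\times\{x\}$ are called \emph{leaves}. The structure $J(\tau(z),x)$ and the form $\omega$ define a norm $\|\cdot\|_z$ on $T_xX$ and on its exterior powers.

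By Proposition~\ref{prop:J}, each leaf maps holomorphically to the Siegel space of $(T_xX,\omega)$. The Schwarz lemma shows that these maps are uniformly Lipschitz. So there is a constant $C$, depending only on $m$, such that
\begin{equation}\label{eq:schwarz}
\big|\,d_z\log\|\ell\|_z\,\big|\leq C
\end{equation}
for every nonzero multivector $\ell$ on $T_xX$.

The Lyapunov exponents are the growth rates of these norms along geodesics. They exist almost everywhere by \eqref{eq:schwarz} and Oseledets' theorem. The group $G$ acts on $\Gamma\backslash(T^1\Hyp\times X)$ and preserves the natural probability measure. By the Mautner phenomenon, functions invariant under the geodesic flow are $G$-invariant. The exponents are thus $\Gamma$-invariant functions of $x$ alone.

Consider the Hermitian line bundle
\[
L:=\Lambda^m_\C(V,J)=\Lambda^m\big((V\otimes\C)/F\big).
\]
It is holomorphic along the leaves. Call $\ell\in\Lambda^mT_xX$ \emph{Lagrangian} if it is the product of a basis of a Lagrangian subspace. Such a subspace is orthogonal to its image under any compatible $J$. So $\ell$ defines a nowhere vanishing holomorphic section of $L$ along the leaf, with norm $\|\ell\|_z$. The function
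\[
\Phi(z,x):=\Delta_z\log\|\ell\|_z
\]
is therefore independent of $\ell$, and the Chern form of $L$ along the leaves is $-\Phi\,dA/2\pi$. In a symplectic basis adapted to $\ell$, we have $\|\ell\|_z^2=1/\det\operatorname{Im}\Pi(z)$, where $\Pi$ is the period matrix. Hence $\Phi\,dA$ is the pull-back of an invariant K\"ahler form on Siegel space. In particular, $\Phi$ is nonnegative and bounded. It is also real-analytic.

The following is the formula of Kontsevich and Forni \cite{Kon97,For02} in our setting.

\begin{prop}\label{prop:KF}
For every measurable $\Gamma$-invariant set $X'\subset X$,
\[
\int_{X'}(\chi_1+\ldots+\chi_m)\,d\mu=\frac1{2\pi|e(B)|}\int_{\Gamma\backslash(\Hyp\times X')}\Phi\,dA\,d\mu.
\]
\end{prop}

\begin{proof}
Denote the right-hand side by $I$. Let $\ell$ be Lagrangian. By Green's formula, the mean of $\log(\|\ell\|_{z'}/\|\ell\|_z)$ over the circle of radius $t$ about $z$ is
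\[
\int_0^t\frac1{2\pi\sinh r}\int_{d(z,z')<r}\Phi(z',x)\,dA(z')\,dr.
\]
Average over $\ell$, using the unitarily invariant probability measure on the Lagrangian Grassmannian at $(z,x)$. Then integrate over $\Gamma\backslash(\Hyp\times X')$ and divide by $\area(B)=2\pi|e(B)|$. A disc of radius $r$ has area $2\pi(\cosh r-1)$ and the measure is $G$-invariant. The result is therefore $I\int_0^t\tanh(r/2)\,dr$, which is asymptotic to $It$.

At an Oseledets regular point, the $m$-vectors that grow at a rate less than $\chi_1+\ldots+\chi_m$ form a linear subspace. This subspace misses the Lagrangian $m$-vector spanned by the unstable space and a Lagrangian subspace of the central space. By analyticity, it misses almost every Lagrangian $m$-vector. We divide by $t$ and conclude by dominated convergence, using \eqref{eq:schwarz}.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proof}

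It remains to compute $\int_W\Phi\,dA\,d\mu$.

\subsection{Filling in the cusps}

The form $\omega$ pulls back to a closed $\Gamma$-invariant form on $\Hyp\times X$. It descends to a form $\Omega$ on $W$ whose kernel is tangent to the leaves. In particular, $\Omega^{m+1}=0$.

Consider a cusp, with coordinate $z=t+iy$ modulo $t\mapsto t+1$. Complete the curves of its multitwist to a pants decomposition. By Lemma~\ref{lem:toric}, the monodromy is the time-one map of a Hamiltonian flow $\varphi_t$ that commutes with the associated torus. The map $(t,y,x)\mapsto(t+iy,\varphi_t(x))$ trivializes $W$ near the cusp. In this trivialization,
\[
\Omega=\omega+d(H\,dt),\qquad H=\epsilon\sum_\gamma k_\gamma H_\gamma+\text{constant}.
\]
The sign $\epsilon=\pm1$ is the same for all cusps. We choose the constant so that $\int_XH\,d\mu=0$.

These trivializations extend $W$ to a bundle $Y$ over the closed surface $\overline B$, with Hamiltonian transition maps. Fix a large height $R$. Let $B_R$ be the complement of the regions $\{y>R\}$ in $\overline B$. The part of $Y$ over the closure of each such region is called a \emph{cap}. It is the product of a disc with $X$.

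Choose a function $\psi(y)$ equal to $1$ for $y\leq R+1$ and to $0$ for large $y$. Define a closed form $\overline\Omega$ on $Y$ to be $\Omega$ over $B_R$, and
\[
\overline\Omega:=\omega+d(\psi H\,dt)
\]
on each cap. There, $\overline\Omega^{m+1}=(m+1)\psi'H\,dy\wedge dt\wedge\omega^m$. Since $H$ has mean zero, $\int_Y\overline\Omega^{m+1}=0$. Theorem~\ref{thm:vanishing} gives
\begin{equation}\label{eq:zero}
\int_Yc_1(V)\wedge\overline\Omega^m=0.
\end{equation}

Keep $J$ over $B_R$ and extend it over the caps as any compatible complex structure on $V$. This extends $L$ to $Y$. Choose a unitary connection $\nabla$ on $L$ that restricts to the Chern connection along the leaves over $B_R$. Its Chern form $c_1(\nabla)$ represents $c_1(V)$. The contribution of $B_R$ to \eqref{eq:zero} is
\begin{equation}\label{eq:bulk}
-\frac1{2\pi}\int_{W|_{B_R}}\Phi\,dA\,d\mu.
\end{equation}

\subsection{The contribution of a cap}

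For the pants decomposition attached to a cusp, let $Z_P:=\{u_P=0\}$. These are the coordinate hyperplanes of Lemma~\ref{lem:toric}. For a function $H$ on $X$, set
\[
\mathcal L(H):=m\sum_P\left(\int_{Z_P}H\,\omega^{m-1}-\int_XH\,\omega^m\right).
\]

\begin{lem}\label{lem:cap}
The integral of $c_1(\nabla)\wedge\overline\Omega^m$ over the cap is $\mathcal L(H)+O(1/R)$.
\end{lem}

\begin{proof}
Let $\ell$ be the exterior product of $m$ generators of the torus action. It is invariant under $\varphi_t$, and hence constant along the leaves. Outside $\bigcup Z_P$, it is Lagrangian. So it defines a smooth section of $L$ over the cap, whose zero set $Z$ is the product of the disc with $\bigcup Z_P$.

In an affine chart of $\CP^m$, the generators may be taken to be the rotations of the $m$ coordinates $z_P$. Locally, we thus have
\[
|\ell|\asymp\prod|z_P|,\qquad |\nabla\ell|\lesssim|\ell|\sum|z_P|^{-1}.
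\]
The section therefore vanishes transversally at the smooth points of $Z$. Its multiplicity there is $+1$. Indeed, this is so for the standard complex structure, and any two compatible structures are homotopic.

Let $\beta:=\operatorname{Im}(\nabla\ell/\ell)$. Outside $Z$, we have $c_1(\nabla)=-d\beta/2\pi$. Stokes' theorem gives
\begin{equation}\label{eq:stokes}
\int_{\text{cap}}c_1(\nabla)\wedge\overline\Omega^m
=\int_Z\overline\Omega^m-\frac1{2\pi}\int_{\partial(\text{cap})}\beta\wedge\overline\Omega^m.
\end{equation}
The singular set of $Z$ adds no term. It has real codimension four, so it can be removed by cut-off functions whose differentials tend to zero in $L^3$, while $\beta$ lies in $L^{3/2}$.

On the boundary of the cap, $\overline\Omega=\Omega$. Only the restriction of $\beta$ to the leaves then enters the last integral. Along a leaf, $\nabla\ell/\ell=\partial\log\|\ell\|^2$, which is bounded by \eqref{eq:schwarz}. The bound is independent of $x$ and $R$, and the horocycle $\{y=R\}$ has length $1/R$. So the last term of \eqref{eq:stokes} is $O(1/R)$.

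Finally, the disc is oriented by $dt\wedge dy$, so $\int\psi'\,dy\wedge dt=1$. Hence
\[
\int_Z\overline\Omega^m=m\sum_P\int_{Z_P}H\,\omega^{m-1}=\mathcal L(H).\qedhere
\]
\end{proof}

\begin{lem}\label{lem:simplex}
We have $\displaystyle\mathcal L(H_\gamma)=\frac{\lambda\,w(\gamma)}{(n-1)(n-2)}$.
\end{lem}

\begin{proof}
Let $r=m+1=n-2$. The functions $u_P$ push $\omega^m$ forward to the uniform probability measure on the simplex with $r$ coordinates. They push $\omega^{m-1}|_{Z_P}$ forward to the uniform probability measure on the corresponding facet. On a simplex with $d$ coordinates, each coordinate has mean $1/d$, and the product of two distinct coordinates has mean $1/(d(d+1))$. It follows first that $\mathcal L$ vanishes on affine functions of the $u_P$.

The two sides of $\gamma$ contain $p=j-1$ and $q=n-j-1$ pairs of pants, so $p+q=r$ and $pq=w(\gamma)$. The function $u_\gamma(1-u_\gamma)$ is a sum of $pq$ products of two distinct coordinates. Each product vanishes on two facets and has mean $1/((r-1)r)$ on the other $r-2$. Hence
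\[
\mathcal L\big(u_\gamma(1-u_\gamma)\big)
=(r-1)\,pq\left(\frac{r-2}{(r-1)r}-\frac1{r+1}\right)=-\frac{2pq}{r(r+1)}.
\]
The lemma follows, because $H_\gamma+\frac12\lambda u_\gamma(1-u_\gamma)$ is affine.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Combine \eqref{eq:zero} and \eqref{eq:bulk} with Lemmas~\ref{lem:cap} and~\ref{lem:simplex}, and let $R\to\infty$. We obtain
\[
\frac1{2\pi}\int_W\Phi\,dA\,d\mu
=\frac{\epsilon\,\lambda}{(n-1)(n-2)}\sum_{\text{cusps}}\sum_\gamma k_\gamma w(\gamma).
\]
Since $\Phi\geq0$, either the sum is empty or $\epsilon=1$. Proposition~\ref{prop:KF} with $X'=X$ now gives \eqref{eq:main}.

If the sum is empty, then the family extends to a map from $\overline B$ to the affine variety $\M_{0,n}$, and so it is constant. For a nonconstant family, the real-analytic function $\Phi$ is therefore not identically zero, and it is positive almost everywhere. Proposition~\ref{prop:KF} with $X'=\{\chi_1=0\}$ shows that this set has measure zero.
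\end{proof}

\subsection{Four punctures}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The action of $\Gamma=\PMod(\Sigma)$ on $(X,\mu)$ is ergodic \cite{Mar22}. So $\chi_1$ is constant almost everywhere, and it equals $\lambda/2$ by \eqref{eq:moving}. By \eqref{eq:schwarz}, the growth rate along a ray depends only on $x$ and the endpoint $\zeta$. It is unchanged if we sample the norms at points within bounded distance of the ray.

Equip the compact manifold $X$ with the metric $\|\cdot\|_i$. By equivariance, $\|D_x\varphi_k(v)\|_i=\|v\|_{\varphi_k^{-1}\cdot i}$. Since $d(i,\varphi_k^{-1}\cdot i)=2\log\|\varphi_k\|+O(1)$, the limit in the statement is $2\chi_1=\lambda$.
\end{proof}

\begin{rem}\label{rem:okamoto}
The parameters of Painlev\'e VI can be written as $(\theta_0,\ldots,\theta_4)$ with $2\theta_0+\theta_1+\ldots+\theta_4=1$. The affine Weyl group of type $D_4$ acts on them. It changes neither the cubic surface of monodromy data nor the action of $\Gamma$ on that surface \cite{IIS04,CL09}. Its open fundamental alcove is $\{\theta_0,\ldots,\theta_4>0\}$, which is exactly our range of parameters, with $\theta_0=\lambda/2$. The space $X_\theta$ is the compact component of the real locus of the cubic \cite{BG99}. Thus, for any real parameter off the walls, the exponent on the compact component is the value of $\theta_0$ after reduction to the alcove.
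\end{rem}

\subsection{Measurable conjugacy}

We use Pesin's formula for random diffeomorphisms \cite{BL98,KL06} in the following form. Consider a cocycle $b\mapsto f_b$ of volume-preserving $C^2$ diffeomorphisms of a closed manifold, over an invertible ergodic probability-preserving system. Assume that $\log^+\|f_b^{\pm1}\|_{C^2}$ is integrable. Then the entropy of the skew product relative to its base is the integral of the sum of the positive Lyapunov exponents.

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Take the family that moves one puncture. Choose a fundamental domain for $\Gamma$ made of a relatively compact set and a vertical strip at each cusp. The time-one map of the lifted flow is then a skew product over the time-one map of the geodesic flow of $B$, which is ergodic. The cocycle takes values in $\Gamma$ and does not depend on $\theta$.

On a compact subset of $T^1B$, the cocycle takes finitely many values. At a large height $y$ in a cusp, it is the $k$th power of the multitwist, with $|k|=O(y)$. By Lemma~\ref{lem:toric}, this diffeomorphism and its inverse have $C^2$ norm $O(1+k^2)$. Since $\int^\infty y^{-2}\log y\,dy$ is finite, Pesin's formula applies.

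Almost every geodesic returns infinitely often to a compact set. So the exponents in a fixed metric on $X$ agree with those of Section~\ref{sec:exponents}. By \eqref{eq:moving}, the relative entropy is $\lambda/(n-2)$.

A measure-preserving equivariant map $X_\theta\to X_{\theta'}$ induces a factor map between the two skew products over the same base. Relative entropy does not increase under such a map. Hence $\lambda'\leq\lambda$.
\end{proof}

\end{document}
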